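\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm,a4paper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\JJ}{\mathbb J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Soliton resolution at maximal charge]{Soliton resolution at maximal charge for the nonlinear Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L71; Secondary 35B40, 35B35, 35C08}
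\keywords{Nonlinear Klein-Gordon equation, soliton resolution, standing waves, critical frequency, threshold solution}

\begin{abstract}
We study the nonlinear Klein-Gordon equation
\[
\partial_{tt}u-\Delta u+u=|u|^{p-1}u,\qquad x\in\R^d,\quad 1<p<1+\tfrac4d .
\]
Its ground state standing waves lose stability at a critical frequency $\omega_c$. The instability at $\omega_c$ itself is due to Ohta and Todorova for $d\ge2$ and to Wu for $d=1$. We show that this frequency also governs large solutions. The charge and energy of a forward global solution satisfy $2\omega_c|Q|\le(1+\omega_c^2)E$, and we prove soliton resolution in the case of equality: as $t\to\infty$, the solution approaches sums of decoupled standing waves of critical frequency, with no radiation. The dimension and the energy are arbitrary, and no symmetry or decay is assumed. The resolution persists, up to a small error, when equality almost holds. We construct multi-solitons for which equality holds. At the lowest energy we show, for $d\le4$, that up to symmetries there is exactly one forward global solution besides the standing wave.
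\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the long-time behavior of complex-valued solutions of
\begin{equation}\label{NKG}
\partial_{tt}u-\Delta u+u=f(u),\qquad f(u)=|u|^{p-1}u,\qquad x\in\R^d,
\end{equation}
where $d\ge1$ and $1<p<1+\frac4d$. The Cauchy problem is locally well posed for $\vec u=(u,u_t)$ in $\HH=H^1\times L^2$ \cite{GV}, and the flow conserves the charge, momentum and energy
\begin{gather*}
Q=\im\int\bar uu_t\,dx,\qquad P=\re\int\nabla u\,\bar u_t\,dx,\\
E=\frac12\int\big(|u_t|^2+|\nabla u|^2+|u|^2\big)dx-\frac1{p+1}\int|u|^{p+1}dx .
\end{gather*}
For $|\nu|<1$ there is a standing wave $e^{i\nu t}\phi_\nu$, where $\phi_\nu$ is the positive radial solution of
\begin{equation}\label{Ell}
-\Delta\varphi+(1-\nu^2)\varphi=f(\varphi).
\end{equation}
We write $\vec\phi_\nu=(\phi_\nu,i\nu\phi_\nu)$. The charge of this wave is largest at the critical frequency
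\[
\omega_c=\sqrt{\frac{p-1}{4-(d-1)(p-1)}} .
\]
Let $E_c$ and $Q_c$ be the energy and the charge of $\vec\phi_{\omega_c}$.

The wave is orbitally stable for $\omega_c<|\nu|<1$ by Shatah \cite{Sh}, and unstable for $|\nu|<\omega_c$ by Shatah and Strauss \cite{SS}. At $\omega_c$ the theory of Grillakis, Shatah and Strauss \cite{GSS} degenerates. For $p\ge2$, instability at $\omega_c$ follows from the work of Comech and Pelinovsky \cite{CP} and Maeda \cite{Ma}. Ohta and Todorova \cite{OT} proved instability by blow-up for $d\ge2$, using radial perturbations; see \cite{LOT} for a smaller range of frequencies on the line. Wu \cite{Wu} completed the picture by proving orbital instability at $\omega_c$ for $d=1$ and all $1<p<5$, and asked whether blow-up occurs there.

These results produce perturbations which leave the wave. They do not describe the solutions which are global. The soliton resolution conjecture predicts that such solutions split into solitary waves and radiation. Results of this kind are known for radial energy-critical waves \cite{DKM} and for Klein-Gordon equations with damping \cite{Fe,BRS,CMY}. Without damping, the dynamics has been classified near the energy of the static ground state for mass-supercritical powers \cite{NS,GK}, by means of an exponentially unstable mode and a scattering theory. Neither is available at the critical wave. Here we prove soliton resolution for \eqref{NKG}, at every energy, in a class defined by the conserved quantities alone.

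\begin{definition}
Let
\[
D=(1+\omega_c^2)E-2\omega_cQ .
\]
A solution is \emph{extremal} if $D=0$. Let $\mathcal B$ be the set of all nonzero complex $H^1$ solutions of \eqref{Ell} with $\nu=\omega_c$, and put $\vec\varphi=(\varphi,i\omega_c\varphi)$ for $\varphi\in\mathcal B$. The distance to multi-solitons is
\[
\mathbf d(\vec u)=\inf\Big\{\Big\|\vec u-\sum_{j=1}^N\vec\varphi_j\Big\|_\HH+\sum_{i<j}\|\varphi_i\varphi_j\|_{L^1}:\ N\ge0,\ \varphi_j\in\mathcal B\Big\}.
\]
Finally, $U_\varepsilon$ is the $\varepsilon$-neighborhood in $\HH$ of the orbit $\{e^{i\theta}\vec\phi_{\omega_c}(\cdot-y)\}$.
\end{definition}

Replacing $u$ by $\bar u$ changes the sign of $Q$, so it is enough to consider positive charge. Our main result is the following.

\begin{thm}\label{main}
Let $d\ge1$ and $1<p<1+\frac4d$, and let $u$ be a solution of \eqref{NKG} on $[0,\infty)$.
\begin{enumerate}
\item $D(u)\ge0$.
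\item If $D(u)=0$, then $\mathbf d(\vec u(t))\to0$ as $t\to\infty$. Moreover, every sequence $t_n\to\infty$ has a subsequence along which
\[
\vec u(t_n)=\sum_{j=1}^N\vec\varphi_j(\cdot-y_{j,n})+o_\HH(1),\qquad |y_{i,n}-y_{j,n}|\to\infty\quad(i\ne j),
\]
with $\varphi_j\in\mathcal B$ and $E(u)=\sum_jE(\vec\varphi_j)$.
\item If $D(u)=0$ and $u$ exists for all $t\in\R$, then $u=e^{i\omega_ct}\varphi$ with $\varphi\in\mathcal B\cup\{0\}$.
\item Given $M,\varepsilon>0$, there are $\delta,T>0$, independent of $u$, such that $\|\vec u(0)\|_\HH\le M$ and $D(u)\le\delta$ imply $\mathbf d(\vec u(t))\le\varepsilon$ for all $t\ge T$.
\end{enumerate}
\end{thm}

For radial solutions with $d\ge2$, part (1) is contained in the argument of \cite{OT}. The substance of the theorem is the case of equality and of near equality. By (1), the extremal global solutions are those which carry the most charge per unit energy. By (3), no collision of critical solitons is elastic: a solution which is a sum of two or more separating critical standing waves as $t\to-\infty$ must blow up.

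On the line, the theorem says that the energy is quantized.

\begin{cor}\label{line}
Let $d=1$ and $1<p<5$, and let $u$ be an extremal solution on $[0,\infty)$. Then $E(u)=NE_c$ for an integer $N\ge0$, and there are $\theta_j(t)$, $y_j(t)$ with $y_{j+1}(t)-y_j(t)\to\infty$ such that
\[
\Big\|\vec u(t)-\sum_{j=1}^Ne^{i\theta_j(t)}\vec\phi_{\omega_c}(\cdot-y_j(t))\Big\|_\HH\to0\qquad\text{as }t\to\infty .
\]
\end{cor}

In every dimension, blow-up is the only way to leave the critical wave.

\begin{cor}\label{dich}
For every $\varepsilon>0$ there is $\delta>0$ such that a solution with $\vec u(0)\in U_\delta$ either blows up in finite positive time or stays in $U_\varepsilon$ for all $t\ge0$.
\end{cor}

Both cases occur arbitrarily close to $\vec\phi_{\omega_c}$. The second occurs for the stable standing waves. The first occurs for the data $(1+a)\vec\phi_{\omega_c}$ with $a>0$ small, which were used in \cite{Wu} and have $D<0$.

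The lowest nonzero level can be classified completely.

\begin{thm}\label{thr}
There is a solution $W$ with $E=E_c$ and $Q=Q_c$ which blows up in finite negative time, is global for positive times, and satisfies
\begin{equation}\label{Was}
\big\|\vec W(t)-e^{i\theta(t)}\vec\phi_{\omega_c-\sigma t^{-2}}\big\|_\HH=o(t^{-2}),\qquad \theta(t)=\omega_ct+\sigma t^{-1}+o(t^{-1}),
\end{equation}
as $t\to\infty$, where $\sigma=\sigma(d,p)>0$. If $d\le4$, then every solution with $E=E_c$ and $Q=Q_c$ either blows up in both time directions or, up to a phase and a space-time translation, is one of $e^{i\omega_ct}\phi_{\omega_c}$, $W(t)$ and $\overline{W(-t)}$.
\end{thm}

This is an analogue of Merle's theorem on minimal mass solutions \cite{Me} and of the threshold theorem of Duyckaerts and Merle \cite{DM}. Our last result shows that several solitons do occur in Theorem \ref{main} (2).

\begin{thm}\label{multi}
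Let $d\ge2$ and $N\ge2$, or $d=1$ and $N=2$. Let $\mathbf n_0,\dots,\mathbf n_{N-1}$ be the vertices of a regular $N$-gon inscribed in a unit circle centered at $0$ (the points $\pm1$ if $d=1$). There are an extremal solution $u$ on $[0,\infty)$ and functions $\theta(t)$ and $y(t)\to\infty$ such that
\[
\Big\|\vec u(t)-e^{i\theta(t)}\sum_j\vec\phi_{\omega_c}(\cdot-y(t)\mathbf n_j)\Big\|_\HH\to0\qquad\text{as }t\to\infty .
\]
\end{thm}

The proofs start from the virial identity of \cite{OT,Wu}, in which $\|u_t-i\omega_cu\|_{L^2}^2$ appears with a sign. We integrate it once more. When $D=0$, the second moment of the energy density is then concave in time. The energy density has no sign, but its time averages are nonnegative up to lower order terms. This suggests part (3), as in Glassey's argument \cite{Gl}. The difficulty is that the moment need not be finite, and that the usual truncation errors are much larger than the dissipation we want to detect. We use part of the dissipation to give the exterior terms a good sign, and then show that concavity itself forces spatial decay. Truncations with a favorable exterior go back to Ogawa and Tsutsumi \cite{OTs}, and their use for a time proportional to the radius appears in \cite{DWZ}. Parts (2) and (4) follow from (3) by compactness, in the spirit of the Liouville theorems of Martel and Merle \cite{MM}. The point is that $D$ is additive over profiles, nonnegative on each of them, and coercive on radiation. No spectral information is used.

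Theorems \ref{thr} and \ref{multi} rest on the reduced equation $\ddot\lambda\approx-\beta\lambda^2$ for the frequency shift, which goes back to \cite{CP}. Existence by compactness and uniqueness by high-order approximation follow the pattern of \cite{DM,RS}. The shooting argument is of the type used in \cite{CMM}. Strongly interacting solitons were constructed in other regimes in \cite{MR,Ar}, the first of these on a regular polygon; see also the kink clusters of \cite{JL}. The mechanism here is that the overlap of the tails takes a little charge from each soliton, which removes the degeneracy.

Some questions remain open. For $D>0$ we obtain only the approximate resolution (4). For $d\ge2$ we do not show that the profiles in (2) are independent of the sequence. For $d=1$ we do not know whether $N\ge3$ occurs.

Section 2 collects basic properties, coercivity and modulation. Theorem \ref{main} and its corollaries are proved in Section 3, which uses only Sections 2.1 and 2.2. Theorems \ref{thr} and \ref{multi} are proved in Sections 4 and 5.

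\section{Preliminary}

\subsection{Notations}
From now on
\[
\omega=\omega_c,\qquad\phi=\phi_{\omega_c},\qquad\kappa=\sqrt{1-\omega^2},\qquad c_p=\tfrac12-\tfrac1{p+1},\qquad\Box=\partial_t^2-\Delta .
\]
All spaces are regarded as real, with $\la g,h\ra=\re\int g\cdot\bar h$, and $f',f''$ are real differentials. The symbol $\|\cdot\|$ is the norm of $\HH$ for pairs and of $H^1$ for functions, and $\|\cdot\|_q$ is the $L^q$ norm. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. For a solution $u$ we put
\[
\cE_0=|u_t|^2+|\nabla u|^2+|u|^2,\qquad\cE=\tfrac12\cE_0-\tfrac1{p+1}|u|^{p+1},\qquad\mu(t,r)=\int_{|x|\ge r}\cE_0(t)\,dx .
\]
The map $u(t)\mapsto\overline{u(-t)}$ preserves \eqref{NKG}, $E$ and $Q$. We call it time reversal.

\subsection{Some basic properties}
We use the following known facts.

\smallskip
(F1) \emph{The Cauchy problem} \cite{GV}. Data in $\HH$ generate a maximal solution $\vec u\in C(I;\HH)$, which depends continuously on the data and is unbounded near a finite endpoint of $I$. It is unique among distributional solutions with $\vec u\in L^\infty_{\rm loc}(I;\HH)$. The speed of propagation is at most one. The local conservation laws hold in distributions, and can be written as
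\begin{gather}
\tfrac12\Box|u|^2=|u_t|^2-|\nabla u|^2-|u|^2+|u|^{p+1},\qquad\partial_t\cE=\operatorname{div}\re(\bar u_t\nabla u),\label{loc1}\\
\partial_t^2\cE=\sum_{j,k}\partial_j\partial_k\re(\partial_ju\,\partial_k\bar u)+\Delta\big(\tfrac14\Box|u|^2-c_p|u|^{p+1}\big).\label{loc2}
\end{gather}

(F2) \emph{The elliptic equation} \cite[Section 8.1]{Ca2}, \cite{GNN,Kw,We}. Every $\varphi\in\mathcal B$ satisfies the Pohozaev identity $\|\nabla\varphi\|_2^2=dc_p\|\varphi\|_{p+1}^{p+1}$. The minimizers on $\mathcal B$ of
\[
J(v)=\tfrac12\|\nabla v\|_2^2+\tfrac{\kappa^2}2\|v\|_2^2-\tfrac1{p+1}\|v\|_{p+1}^{p+1}
\]
are the functions $e^{i\theta}\phi(\cdot-y)$. For $d=1$ these are all the elements of $\mathcal B$. The function $\phi$ is radially decreasing, $|\nabla\phi|\lesssim\phi$, and $|x|^{(d-1)/2}e^{\kappa|x|}\phi(x)$ has a positive limit at infinity. The operator $L_-=-\Delta+\kappa^2-\phi^{p-1}$ is nonnegative with kernel $\R\phi$. The operator $L_+=-\Delta+\kappa^2-p\phi^{p-1}$ has Morse index one, and its kernel is spanned by the $\partial_k\phi$.

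\begin{lem}\label{lemD}
Every solution satisfies
\begin{gather}
D=\|u_t-i\omega u\|_2^2+\omega^2\big(\|\nabla u\|_2^2-dc_p\|u\|_{p+1}^{p+1}\big)-\frac{\kappa^2}4\frac{d^2}{dt^2}\|u\|_2^2,\label{Did}\\
D\ge\tfrac12(1-\omega)^2\|\vec u\|^2-\|u\|_{p+1}^{p+1}.\label{Dco}
\end{gather}
If $\varphi\in\mathcal B$, then $D(\vec\varphi)=0$ and $D((1+a)\vec\varphi)<0$ for small $a>0$. Moreover $E(\vec\varphi)\ge E_c$, with equality only for $\varphi=e^{i\theta}\phi(\cdot-y)$.
\end{lem}

\begin{proof}
Expanding the square gives
\[
D-\|u_t-i\omega u\|_2^2=\tfrac{\kappa^2}2\big(\|u\|_2^2-\|u_t\|_2^2\big)+\tfrac{1+\omega^2}2\|\nabla u\|_2^2-\tfrac{1+\omega^2}{p+1}\|u\|_{p+1}^{p+1}.
\]
We eliminate $\|u\|_2^2-\|u_t\|_2^2$ by \eqref{loc1}. The definition of $\omega$ reads $p-1-\omega^2(p+3)=-d(p-1)\omega^2$, and \eqref{Did} follows. The bound $2|Q|\le\|\vec u\|^2$ gives \eqref{Dco}.

By \eqref{Did} and the Pohozaev identity, $D(\vec\varphi)=0$. Hence $J(\varphi)=E-\omega Q=\frac{\kappa^2}2E(\vec\varphi)$, and (F2) gives the statement on the energy. Since $E'=\omega Q'$ at $\vec\varphi$, the derivative of $D((1+a)\vec\varphi)$ at $a=0$ is $-2\omega\kappa^2Q(\vec\varphi)<0$.
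\end{proof}

The next lemma is due to Cazenave \cite{Ca1}, and uses Levine's concavity argument.

\begin{lem}\label{bdd}
A solution on $[0,\infty)$ is bounded in $\HH$ by a constant depending only on a bound for $\|\vec u(0)\|$.
\end{lem}

\begin{proof}
The function $g=\|u\|_2^2$ satisfies
\[
g''=(p+3)\|u_t\|_2^2+(p-1)\|u\|^2-2(p+1)E .
\]
Suppose that $g'>0$ and $(p-1)g>2(p+1)E$ at some time. Both inequalities then persist, and $gg''\ge\frac{p+3}4(g')^2$. So $g^{-(p-1)/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. Therefore $g\le\max\{g(0),\frac{2(p+1)}{p-1}E\}$. Since $d(p-1)<4$, the energy and the Gagliardo-Nirenberg inequality bound $\|\vec u\|$.
\end{proof}

\begin{lem}\label{ext}
There are $\eta_0,C_0>0$ such that $\mu(t_0,r)\le\eta_0$ implies
\[
\mu(t,r+1+|t-t_0|)\le C_0\,\mu(t_0,r)
\]
for all $t$ in the interval of existence.
\end{lem}

\begin{proof}
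Multiply $\vec u(t_0)$ by a cutoff equal to $0$ for $|x|\le r$ and to $1$ for $|x|\ge r+1$. By energy conservation and Sobolev's inequality, the new solution is global with squared norm $O(\mu(t_0,r))$. It agrees with $u$ for $|x|\ge r+1+|t-t_0|$.
\end{proof}

\subsection{Coercivity}
Near the critical wave we use the variables
\[
\vec v=(v,w)=e^{-i\omega t}(u,u_t-i\omega u).
\]
In these variables the wave is $\Phi=(\phi,0)$, and \eqref{NKG} becomes
\[
\partial_t\vec v=\JJ S'(\vec v),\qquad S=E-\omega Q=\tfrac12\|w\|_2^2+J(v),\qquad\JJ=\begin{pmatrix}0&1\\-1&-2i\omega\end{pmatrix}.
\]
The operator $\JJ$ is skew-adjoint. Put $\Omega(\xi,\xi')=\la\JJ^{-1}\xi,\xi'\ra$. The functionals $Q$ and $P$ are quadratic forms in $\vec v$, with $Q'(\vec v)=\JJ^{-1}(i\vec v)$ and $P_k'(\vec v)=\JJ^{-1}\partial_k\vec v$. Let $\LL=S''(\Phi)$ and $\cA=\JJ\LL$, so that
\[
\cA(h,w)=\big(w,\,-L_+\re h-iL_-\im h-2i\omega w\big).
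\]

Let $\YY$ be the space of smooth functions all of whose derivatives are $O(e^{-a|x|})$ for every $a<\kappa$. It contains $\phi$. By the standard decay estimates for Schr\"odinger operators, $g\in H^1$ and $L_\pm g\in\YY$ imply $g\in\YY$. If $g\in\YY$, then all derivatives of $g/\phi$ are $O(e^{\epsilon|x|})$ for every $\epsilon>0$.

By scaling, $q(\nu):=Q(\vec\phi_\nu)=\nu(1-\nu^2)^{\frac2{p-1}-\frac d2}\|\phi_0\|_2^2$. Thus $q'(\nu)$ is a positive multiple of $\omega^2-\nu^2$, and
\[
q'(\omega)=0,\qquad q''(\omega)<0 .
\]
Let $\psi_1=\partial_\nu\phi_\nu|_{\nu=\omega}$. Then $L_+\psi_1=2\omega\phi$ and $\la\phi+2\omega\psi_1,\phi\ra=q'(\omega)=0$. So there are real radial $\psi_2,\psi_3\in\YY$ with
\[
L_-\psi_2=-\phi-2\omega\psi_1,\qquad L_+\psi_3=2\omega\psi_2-\psi_1 .
\]
Define
\begin{gather*}
e_0=(i\phi,0),\quad e_1=(\psi_1,i\phi),\quad e_2=(i\psi_2,\psi_1),\quad e_3=(\psi_3,i\psi_2),\\
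g_k=(\partial_k\phi,0),\qquad\tilde g_k=(i\omega x_k\phi,\partial_k\phi)\qquad(1\le k\le d).
\end{gather*}
Then $\cA e_0=\cA g_k=0$, $\cA e_j=e_{j-1}$ for $j=1,2,3$, and $\cA\tilde g_k=g_k$. Let $\KK$ be the span of these vectors and $\ZZ$ its $\Omega$-orthogonal space in $\HH$. We put
\[
m=\la\LL e_2,e_2\ra>0,\qquad m'=\la\LL\tilde g_k,\tilde g_k\ra>0,\qquad\beta=-\frac{q''(\omega)}{2m}>0 .
\]

\begin{lem}\label{coer}
Every $\xi\in\HH$ has a unique decomposition
\[
\xi=\sum_{j=0}^3\lambda_je_j+\sum_{k=1}^d(a_kg_k+b_k\tilde g_k)+z,\qquad z\in\ZZ .
\]
Each coordinate $\lambda_j(\xi)$, $a_k(\xi)$, $b_k(\xi)$ is the pairing of $\xi$ with an element of $\YY^2$. The spaces $\KK$ and $\ZZ$ are $\cA$-invariant and $\LL$-orthogonal, and $\cA$ is a bijection of $\ZZ\cap\YY^2$. Moreover $\la\LL z,z\ra\gtrsim\|z\|^2$ on $\ZZ$, and
\begin{gather}
Q(\Phi+\xi)=Q_c-m\lambda_3+Q(\xi),\qquad P(\Phi+\xi)=m'b+P(\xi),\label{QP}\\
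\la\LL\xi,\xi\ra\ge c\|\xi-\lambda_1e_1\|^2-C\|\xi\|\big(|\lambda_0|+|\lambda_3|+|a|\big).\label{co}
\end{gather}
\end{lem}

\begin{proof}
The form $\Omega$ is antisymmetric and $\Omega(\cA\xi,\xi')=\la\LL\xi,\xi'\ra$ is symmetric. This gives
\begin{gather*}
\Omega(e_0,e_1)=q'(\omega)=0,\quad\Omega(e_0,e_2)=\Omega(e_1,e_3)=0,\quad\Omega(e_1,e_2)=-\Omega(e_0,e_3)=m,\\
\Omega(g_k,g_l)=0,\qquad\Omega(g_k,\tilde g_l)=m'\delta_{kl}.
\end{gather*}
The $e_j$ are $\Omega$-orthogonal to $g_k$ and $\tilde g_k$ by parity. So $\Omega$ is nondegenerate on $\KK$. The decomposition, the invariance, the $\LL$-orthogonality and \eqref{QP} follow, and
\begin{equation}\label{quad}
\la\LL\xi,\xi\ra=m\lambda_2^2+m'|b|^2+\la\LL z,z\ra-2m\lambda_1\lambda_3+\la\LL e_3,e_3\ra\lambda_3^2 .
\end{equation}

By (F2), $\LL$ has Morse index one and its kernel lies in $\KK$. By \eqref{quad} its form takes negative values on $\KK$, so it is nonnegative on $\ZZ$. A null vector in $\ZZ$ is $\LL$-orthogonal to $\ZZ$ and to $\KK$. It therefore lies in the kernel, and so vanishes. The form is a compact perturbation of a coercive one, so it is coercive on $\ZZ$. Now \eqref{quad} gives \eqref{co}.

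Finally, if $F\in\ZZ\cap\YY^2$, then $\JJ^{-1}F$ is orthogonal to the kernel of $\LL$. So $\cA\xi=F$ has a solution in $\YY^2$, and its projection on $\ZZ$ is the unique solution in $\ZZ$.
\end{proof}

\subsection{Modulation}
For $p<2$ the function $f$ is not $C^2$, but the decay of the test functions makes up for this. Put $\mathcal N(h)=f(\phi+h)-f(\phi)-f'(\phi)h$.

\begin{lem}\label{nonl}
Let $\gamma=\frac12\min(1,p-1)$. For $Y\in\YY$ and $h,g\in H^1$ with $\|h\|\le1$,
\[
\big\la Y,\big(f'(\phi+h)-f'(\phi)\big)g\big\ra=\la Y,f''(\phi)(h,g)\ra+O\big(\|h\|^{1+\gamma}\|g\|\big),
\]
and the first term on the right is a bounded bilinear form on $H^1$.
\end{lem}

\begin{proof}
By homogeneity, for $s>0$ and $h\in\mathbb C$,
\begin{equation}\label{pt}
|f'(s+h)-f'(s)-f''(s)h|\lesssim s^{p-2-\gamma}|h|^{1+\gamma}+\mathbf 1_{p>2+\gamma}|h|^{p-1}.
\end{equation}
Since $\gamma<p-1$, the functions $Y\phi^{p-2}$ and $Y\phi^{p-2-\gamma}$ decay exponentially. Now use the inequalities of H\"older and Sobolev.
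\end{proof}

\begin{lem}\label{mod}
Let $P=0$, and let $\vec u(t)\in U_\varepsilon$ on an interval, with $\varepsilon$ small. There are $C^1$ functions $\theta,y$ such that
\[
\vec v=e^{i\theta}(\Phi+\xi)(\cdot-y),\qquad\lambda_0(\xi)=0,\quad a(\xi)=0,
\]
and $\|\xi\|$ is comparable to the distance from $\vec u$ to the orbit. Writing $\lambda_j=\lambda_j(\xi)$, we have
\begin{gather*}
|\dot\theta-\lambda_1|+|\dot y|+|\dot\lambda_1-\lambda_2|\lesssim\|\xi\|^2,\\
\dot\lambda_2=\frac{Q_c-Q(u)}m+B(\xi)+o(\|\xi\|^2),
\end{gather*}
where $B$ is a bounded quadratic form on $\HH$ with $B(e_1)=-\beta$.
\end{lem}

\begin{proof}
The implicit function theorem gives $\theta$ and $y$. They are $C^1$ because the conditions are pairings with smooth functions. Let $h$ be the first component of $\xi$. Then
\begin{equation}\label{xi}
\partial_t\xi=\cA\xi+(0,\mathcal N(h))-i\dot\theta(\Phi+\xi)+\dot y\cdot\nabla(\Phi+\xi).
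\end{equation}
By Lemma \ref{nonl}, the coordinates of $(0,\mathcal N(h))$ are $O(\|\xi\|^2)$. By \eqref{QP}, $b=O(\|\xi\|^2)$. Taking the coordinates $\lambda_0$, $a$ and $\lambda_1$ in \eqref{xi} gives the first estimate. Taking $\lambda_2$ and using \eqref{QP} gives the second, with
\begin{equation}\label{B}
B(\xi)=\frac{Q(\xi)}m+\lambda_2\big((0,\tfrac12f''(\phi)(h,h))\big)-\lambda_1(\xi)\lambda_2(i\xi).
\end{equation}
To compute $B(e_1)$, apply this to the standing wave of frequency $\omega+s$. There $\xi=se_1+O(s^2)$ is independent of time, so
\[
0=\frac{q(\omega)-q(\omega+s)}m+s^2B(e_1)+o(s^2).\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

\subsection{Localized virial inequalities}
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $R\ge2$ put
\[
\Theta_R(x)=\int_0^{|x|}2r\chi(r/R)\,dr,\qquad\zeta_R(x)=1-\chi(2|x|/R).
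\]
Then $\Theta_R=|x|^2$ for $|x|\le R$, $\Theta_R\sim\min(|x|,R)^2$, and $\nabla^2\Theta_R\le2\,\mathrm{Id}$. Also $\zeta_R=0$ for $|x|\le R/2$ and $\zeta_R=1$ for $|x|\ge R$. Define
\begin{align*}
V_R(t)&=\int\Theta_R\,\cE\,dx-\int\Big(\frac14\Delta\Theta_R+\frac{\kappa^2}{2\omega^2}(1-\zeta_R^2)\Big)|u|^2dx,\\
G_R(t)&=\int_{|x|\le R/2}|u_t-i\omega u|^2dx+\mu(t,R).
\end{align*}
For a time interval $I$, let $h_I$ be a smooth probability density supported in $I$ with $\|h_I''\|_{L^1}\lesssim|I|^{-2}$. In Sections 3.1--3.3 the solution is bounded in $\HH$. Constants may depend on this bound, but not on $R$ or $I$.

\begin{lem}\label{vir}
There is $\eta_1\in(0,\eta_0]$ such that, whenever $\mu(t,R/2)\le\eta_1$,
\begin{equation}\label{conc}
V_R''(t)\le\frac2{\omega^2}D-cG_R(t)+CR^{-2}.
\end{equation}
Without any smallness assumption,
\begin{equation}\label{pos}
\int h_IV_R\,dt\ge c\iint h_I\min(|x|,R)^2\cE_0\,dx\,dt-C\big(1+R^2|I|^{-2}\big).
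\end{equation}
\end{lem}

\begin{proof}
By \eqref{loc2} and the properties of $\Theta_R$,
\[
\frac{d^2}{dt^2}\int\Big(\Theta_R\cE-\frac14\Delta\Theta_R|u|^2\Big)\le2\big(\|\nabla u\|_2^2-dc_p\|u\|_{p+1}^{p+1}\big)+C\int\zeta_R^2|u|^{p+1}+CR^{-2}.
\]
By \eqref{Did}, the first term on the right equals
\[
\frac2{\omega^2}\big(D-\|u_t-i\omega u\|_2^2\big)+\frac{\kappa^2}{2\omega^2}\frac{d^2}{dt^2}\|u\|_2^2 .
\]
In the exterior we use $2|u||u_t|\le|u|^2+|u_t|^2$ and then \eqref{loc1}:
\begin{align*}
|u_t-i\omega u|^2&\ge\tfrac12(1-\omega)^2\big(|u_t|^2+|u|^2\big)+\tfrac{\kappa^2}2\big(|u_t|^2-|u|^2\big)\\
&\ge\tfrac12(1-\omega)^2\cE_0+\tfrac{\kappa^2}4\Box|u|^2-|u|^{p+1}.
\end{align*}
Multiply this by $\zeta_R^2$ and integrate. The second time derivatives are exactly those included in $V_R$, and we obtain
\[
V_R''\le\frac2{\omega^2}\Big(D-\int(1-\zeta_R^2)|u_t-i\omega u|^2-\frac{(1-\omega)^2}2\int\zeta_R^2\cE_0\Big)+C\int\zeta_R^2|u|^{p+1}+CR^{-2}.
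\]
By the inequalities of H\"older and Sobolev,
\[
\int\zeta_R^2|u|^{p+1}\le\|u\|_{L^{p+1}(|x|\ge R/2)}^{p-1}\|\zeta_Ru\|_{p+1}^2\lesssim\mu(t,R/2)^{\frac{p-1}2}\Big(\int\zeta_R^2\cE_0+R^{-2}\Big).
\]
This term is absorbed if $\eta_1$ is small, and \eqref{conc} follows.

Eliminating $|u|^{p+1}$ from $\cE$ by \eqref{loc1} gives
\[
\cE\ge c_p\cE_0-\frac1{2(p+1)}\Box|u|^2 .
\]
Test this against $h_I(t)\Theta_R(x)$. Since $|\Theta_R|\lesssim R^2$ and $|\Delta\Theta_R|\lesssim1$, we get \eqref{pos}.
\end{proof}

We also need the size of $V_R$ at time zero. Put
\[
F(R)=\int\min(|x|,R)^2\cE_0(0)\,dx=2\int_0^Rr\mu(0,r)\,dr .
\]
We have $\cE\le\frac12\cE_0$ and $|\nabla\Theta_R|\lesssim\min(|x|,R)$. By \eqref{loc1} and dominated convergence, as $R\to\infty$,
\begin{equation}\label{init}
V_R(0)\le C(F(R)+1),\qquad F(R)=o(R^2),\qquad V_R'(0)=o(R).
\end{equation}

\subsection{Control of the exterior energy}

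\begin{lem}\label{sub}
Let $u$ be a solution on $[0,\infty)$. Then $D\ge0$. If $D=0$, then for each $K>0$,
\begin{equation}\label{slow}
\lim_{R\to\infty}\ \sup_{0\le t\le KR}\mu(t,R/2)=0 .
\end{equation}
\end{lem}

\begin{proof}
The solution is bounded by Lemma \ref{bdd}. For large $R$ and $0\le t\le R/4$, Lemma \ref{ext} gives $\mu(t,R/2)\le C_0\mu(0,R/8)\le\eta_1$. By \eqref{conc} and \eqref{init},
\[
V_R(t)\le\omega^{-2}Dt^2+o(R^2)\qquad\text{uniformly on }[0,R/4].
\]
If $D<0$, this contradicts \eqref{pos} with $I=[R/8,R/4]$.

Let $D=0$ and fix $\epsilon\in(0,1)$. For large $t$, apply \eqref{pos} with $R=4t$ and $I=[(1-\epsilon)t,t]$. We find $t'\in I$ with
\[
(\epsilon t)^2\mu(t',\epsilon t)\le\int\min(|x|,R)^2\cE_0(t')\,dx=o(t^2).
\]
Lemma \ref{ext} then gives $\mu(t,3\epsilon t)\to0$ as $t\to\infty$. Take $3\epsilon\le1/(2K)$. This yields \eqref{slow} for the large times, and continuity of $\vec u$ takes care of a bounded range of times.
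\end{proof}

\subsection{The Liouville theorem}

\begin{lem}\label{liou}
An extremal solution defined for all $t\in\R$ satisfies $u_t=i\omega u$.
\end{lem}

\begin{proof}
Fix $K\ge4$. By \eqref{slow} in both time directions, \eqref{conc} holds on $[-KR,KR]$ for all $R\ge R_0(K)$. For $KR/2\le t\le KR$ we get
\begin{align*}
V_R(t)+V_R(-t)-2V_R(0)&=\int_{-t}^t(t-|s|)V_R''(s)\,ds\\
&\le-cKR\int_{-R}^RG_R(s)\,ds+CK^2 .
\end{align*}
Average over these $t$, and use \eqref{pos} and \eqref{init}. With $C$ independent of $K$,
\begin{equation}\label{key}
KR\int_{-R}^RG_R(s)\,ds\le C\big(F(R)+K^2\big)\qquad(R\ge R_0(K)).
\end{equation}

For $|s|\le R$ we have $\mu(s,R)\le\eta_0$. Lemma \ref{ext}, applied from time $s$ to time $0$, gives
\[
\mu(0,3R)\le C_0\mu(s,R)\le C_0G_R(s).
\]
Recall that $F$ is nondecreasing and $F'(r)=2r\mu(0,r)$. With $r=3R$, \eqref{key} implies
\[
rF'(r)\le\frac{C_1}K\big(F(r)+K^2\big)
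\]
for large $r$, where $C_1$ is independent of $K$. Choose $K\ge2C_1$. Then $F(r)=O(r^{1/2})$. Returning to \eqref{key},
\[
\int_{-R}^R\int_{|x|\le R/2}|u_t-i\omega u|^2dx\,dt=O(R^{-1/2}).
\]
Letting $R\to\infty$ proves the lemma.
\end{proof}

\subsection{Compactness}

\begin{lem}\label{comp}
Let $I=\R$ or $I=(-\infty,0]$. Let $u_n$ be solutions on intervals $I_n\ni0$ which eventually contain each compact subset of $I$. Suppose that $\sup_n\sup_{I_n}\|\vec u_n\|<\infty$ and $D(u_n)\to0$. Then, along a subsequence,
\[
\vec u_n(0)=\sum_{j=1}^N\vec U_j(0,\cdot-y_{j,n})+o_\HH(1),\qquad|y_{i,n}-y_{j,n}|\to\infty\quad(i\ne j),
\]
where $N\ge0$ and the $U_j$ are extremal solutions on $I$ with $\|\vec U_j(0)\|\ge c_*(d,p)>0$. Moreover $E(u_n)\to\sum_jE(U_j)$.
\end{lem}

\begin{proof}
Apply the profile decomposition for bounded sequences in $H^1$ \cite[Proposition 3.1]{HK} to $u_n(0)$. Take weak limits of $\partial_tu_n(0)$ along the same translations. For every $l$ up to the number of profiles, which may be infinite, we obtain
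\[
\vec u_n(0)=\sum_{j=1}^l\vec U_j(0,\cdot-y_{j,n})+\vec r_n^{\,l}.
\]
Here $\vec U_j(0)\ne0$ is the weak limit of $\vec u_n(0,\cdot+y_{j,n})$, the translations diverge from each other, and $\limsup_n\|r_n^l\|_{p+1}$ tends to $0$ as $l$ tends to the number of profiles. The squared norm, $Q$ and $\|\cdot\|_{p+1}^{p+1}$ are asymptotically addit in this decomposition. Hence so are $E$ and $D$.

By local compactness, a subsequence of $u_n(t,\cdot+y_{j,n})$ converges to a distributional solution on $I$ which is bounded in $\HH$. By (F1) it is the solution $U_j$ with data $\vec U_j(0)$. So $U_j$ exists on $I$, and $D(U_j)\ge0$ by Lemma \ref{sub} and time reversal. Using \eqref{Dco} for the remainder,
\[
\sum_{j\le l}D(U_j)+\tfrac12(1-\omega)^2\limsup_n\|\vec r_n^{\,l}\|^2\le\limsup_n\|r_n^l\|_{p+1}^{p+1}.
\]
Letting $l$ increase shows that $D(U_j)=0$ for all $j$. Then \eqref{Dco} and Sobolev's inequality give $\|\vec U_j(0)\|\ge c_*$. So there are finitely many profiles, and the last remainder tends to $0$ in $\HH$.
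\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) is Lemma \ref{sub}, and part (3) is Lemma \ref{liou}.

Let $u_n$ be solutions on $[0,\infty)$ with bounded data and $D(u_n)\to0$, and let $t_n\to\infty$. By Lemma \ref{bdd}, we can apply Lemma \ref{comp} to $u_n(t_n+\cdot)$ with $I=\R$. By (3), each profile is a standing wave $e^{i\omega t}\varphi_j$ with $\varphi_j\in\mathcal B$. Hence, along a subsequence,
\begin{equation}\label{dec}
\vec u_n(t_n)=\sum_{j=1}^N\vec\varphi_j(\cdot-y_{j,n})+o_\HH(1),\qquad E(u_n)\to\sum_{j=1}^NE(\vec\varphi_j),
\end{equation}
with diverging translations. In particular $\mathbf d(\vec u_n(t_n))\to0$. This proves (4) by contradiction. Taking $u_n=u$ proves (2). \qed

\begin{proof}[Proof of Corollaries \ref{line} and \ref{dich}]
If $d=1$, every profile is a ground state. So $N=E(u)/E_c$ does not depend on the sequence, and Corollary \ref{line} follows.

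Suppose that Corollary \ref{dich} fails. Then there are forward global $u_n$ with $\vec u_n(0)\to\vec\phi_\omega$, and times $t_n$ with $\vec u_n(t_n)\notin U_\varepsilon$. Continuous dependence gives $t_n\to\infty$. The total energy in \eqref{dec} is $E_c$. By Lemma \ref{lemD} there is one profile, and it is a ground state. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thr}}

By Theorem \ref{main} (2) and Lemma \ref{lemD}, a nonzero extremal solution on a half-line has $E\ge E_c$. If $E=E_c$, then its distance to the orbit of $\vec\phi_\omega$ tends to zero, and in particular $P=0$. We say that $u$ is a \emph{threshold solution} if it exists on a right half-line, has $E=E_c$ and $Q=Q_c$, and is not of the form $e^{i\omega t}\varphi$. By Theorem \ref{main} (3), a threshold solution blows up in finite negative time. It remains to prove existence, the asymptotics \eqref{Was}, and uniqueness.

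\subsection{Existence}
Let $\vec u_n(0)=(1+\frac1n)\vec\phi_\omega$. For large $n$ we have $D(u_n)<0$, so $u_n$ blows up. It therefore leaves $U_1$ at a first time $T_n$, and $T_n\to\infty$ by continuous dependence. Apply Lemma \ref{comp} to $u_n(T_n+\cdot)$ with $I=(-\infty,0]$. Each profile has energy at least $E_c$, so there is exactly one. At time $0$ it is at distance $1$ from the orbit. Its time reversal is a threshold solution.

\subsection{Control of the parameters}

\begin{lem}\label{rate}
Let $u$ be a threshold solution, and put $\sigma=6/\beta$. After a fixed change of phase and a translation in space,
\begin{equation}\label{rough}
\vec v=e^{i\theta}(\Phi+\xi),\qquad\lambda_0(\xi)=0,\qquad\xi=-\frac\sigma{t^2}e_1+o(t^{-2}),\qquad\theta=\frac\sigma t+o(t^{-1}).
\end{equation}
In particular $u$ satisfies \eqref{Was}.
\end{lem}

\begin{proof}
We first use the decomposition of Lemma \ref{mod}. Here $\xi\to0$, and $\xi(t)\ne0$ since $u$ is not the standing wave. As $S(\Phi+\xi)=S(\Phi)$, we have $\la\LL\xi,\xi\ra=o(\|\xi\|^2)$. By \eqref{QP}, $\lambda_3=O(\|\xi\|^2)$. So \eqref{co} gives $\xi=\lambda_1e_1+o(|\lambda_1|)$. Therefore, for large $t$, we have $\lambda_1\ne0$ and
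\[
\lambda_2=o(|\lambda_1|),\qquad\dot\lambda_1=\lambda_2+O(\lambda_1^2),\qquad\dot\lambda_2=-(\beta+o(1))\lambda_1^2 .
\]
Thus $\lambda_2$ decreases to $0$, and $\int_t^\infty\lambda_1^2=O(\lambda_2(t))$. It follows that $g(t)=\int_t^\infty\lambda_2$ is finite and that
\[
\lambda_1=-g+O(\lambda_2)=-(1+o(1))g .
\]
Hence $\ddot g=(\beta+o(1))g^2$. Multiplying by $\dot g$ and integrating gives $\dot g^2=(\frac{2\beta}3+o(1))g^3$, and then $t^2g\to6/\beta$.

Now $\dot\theta=-(\sigma+o(1))t^{-2}$ and $\dot y=O(t^{-4})$. We may assume that $\theta$ and $y$ tend to $0$, so $y=O(t^{-3})$. Dropping the translation by $y$ changes $\xi$ by $o(t^{-2})$. A change of $\theta$ of the same size restores $\lambda_0(\xi)=0$.
\end{proof}

\subsection{Control of the remainder}
For $p$ close to $1$, the bound $\xi=O(t^{-2})$ is too weak to compare two solutions, because $f'$ is only H\"older continuous. We show that the unlocalized part of $\xi$ is much smaller.

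\begin{lem}\label{flat}
Let $u$ be as in \eqref{rough}, and let $k\ge5$. There is a finite dimensional space $\mathcal F\subset\YY$ such that the first component of $\xi$ can be written as $h=h_1+h_2$, with
\[
h_1(t)\in\mathcal F,\qquad\|h_1\|\lesssim t^{-2},\qquad\|h_2\|\lesssim t^{1-k}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: an approximate invariant manifold.} We construct polynomial maps $Z:\KK\to\ZZ\cap\YY^2$ and $X:\KK\to\KK$, with $Z(n)=O(|n|^2)$ and $X(n)=\cA n+O(|n|^2)$, such that $U(n)=\Phi+n+Z(n)$ satisfies
\begin{equation}\label{cm}
\|\JJ S'(U(n))-U'(n)X(n)\|\lesssim|n|^k\qquad(|n|\le1).
\end{equation}
The function $f(1+\zeta)$ differs from its Taylor polynomial of degree $k-1$ by $O(|\zeta|^k)$ on all of $\mathbb C$. Take $\zeta=(U_1-\phi)/\phi$, where $U_1$ is the first component of $U$. Then $|\zeta|\le C_\epsilon|n|e^{\epsilon|x|}$, and we fix $\epsilon=\kappa/(4k)$. Thus $f(U_1)=\phi^pf(1+\zeta)$ is a polynomial in $n$ with coefficients in $\YY$, up to an error $O(|n|^k)$ in $L^2$.

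We determine the homogeneous parts $X_j$ and $Z_j$ for $2\le j<k$ by induction. The projection of the equation on $\KK$ defines $X_j$. The projection on $\ZZ$ reads
\[
\cA Z_j(n)-Z_j'(n)\cA n=\text{terms already known}.
\]
The operator $Z_j\mapsto Z_j'(n)\cA n$ is nilpotent and commutes with $\cA$, which is invertible on $\ZZ\cap\YY^2$. So the equation can be solved.

\emph{Step 2: an energy estimate.} Let $n(t)$ be the projection of $\vec v(t)-\Phi$ on $\KK$, with no modulation, and write $\vec v=U(n)+r$. Then $r\in\ZZ$. By \eqref{rough}, $\vec v-\Phi=\theta e_0+O(t^{-2})$. Since $\cA e_0=0$, Lemma \ref{nonl} and \eqref{cm} give
\begin{equation}\label{nr}
|n|+\|r\|\lesssim t^{-1},\qquad|\dot n|\lesssim t^{-2},\qquad|\dot n-X(n)|\lesssim t^{-1}\|r\|+t^{-k}.
\end{equation}
Put $\mathcal R=S(\vec v)-S(U)-\la S'(U),r\ra$. By Lemma \ref{coer}, $\mathcal R\sim\|r\|^2$ for large $t$. Since $S(\vec v)$ is constant and $\JJ$ is skew-adjoint,
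\begin{equation}\label{dR}
\dot{\mathcal R}=\big\la\JJ S'(U)-\dot U,\,S'(\vec v)-S'(U)\big\ra+\big\la\dot U,\,S'(\vec v)-S'(U)-S''(U)r\big\ra .
\end{equation}

In the first term, $\JJ S'(U)-\dot U=U'(n)(X(n)-\dot n)+O(t^{-k})$. For $e\in\KK$ we have $\la e,\LL r\ra=0$, so Lemma \ref{nonl} gives
\[
\big|\la U'(n)e,S'(\vec v)-S'(U)\ra\big|\lesssim t^{-1}|e|\,\|r\|.
\]
By \eqref{nr}, the first term of \eqref{dR} is $O(t^{-2}\|r\|^2+t^{-k}\|r\|)$.

The second term is $-\la\dot U_1,f(U_1+r_1)-f(U_1)-f'(U_1)r_1\ra$, where $r_1$ is the first component of $r$. We have $|\dot U_1|\lesssim t^{-2}e^{-a|x|}$ for each $a<\kappa$. Where $C_\epsilon|n|e^{\epsilon|x|}\le\frac12$, we have $|U_1|\sim\phi$, and the second factor is $O(\phi^{p-2}|r_1|^2+\mathbf 1_{p>2}|r_1|^p)$. Elsewhere $e^{-\kappa|x|/4}\lesssim t^{-k}$, and that factor is $O(|r_1|+|r_1|^p)$. So this term obeys the same bound, and
\[
|\dot{\mathcal R}|\lesssim t^{-2}\mathcal R+t^{-k}\mathcal R^{1/2}.
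\]
Since $\mathcal R\to0$, integration from infinity gives $\|r\|\lesssim t^{1-k}$.

Let $\mathcal F$ be the complex span of the coefficients of $U_1$. Put $h_1=e^{-i\theta}U_1-\phi$ and $h_2=e^{-i\theta}r_1$. Since $\|h\|\lesssim t^{-2}$, the lemma follows.
\end{proof}

\subsection{Uniqueness}
Let $d\le4$, so that $H^1\subset L^{2p}\cap L^4$. Let $u$ and $u^*$ be threshold solutions, normalized as in \eqref{rough}. Both $\xi$ and $\xi^*$ solve the autonomous equation
\begin{equation}\label{aut}
\partial_t\xi=\cA\xi+(0,\mathcal N(h))-i\vartheta(\xi)(\Phi+\xi),\qquad\vartheta(\xi)=\frac{\lambda_1(\xi)+\lambda_0((0,\mathcal N(h)))}{1+\lambda_0(i\xi)} .
\end{equation}
Let $T$ be large. By the intermediate value theorem there is $s=o(T)$ with $\lambda_1(\xi^*(T+s))=\lambda_1(\xi(T))$. We replace $\xi^*$ by $\xi^*(\cdot+s)$. Below, $o(\cdot)$ refers to $T\to\infty$, uniformly in $t\ge T$. In this sense both $\xi$ and $\xi^*$ equal $-\sigma t^{-2}e_1+o(t^{-2})$. We denote differences by $\delta$, and put
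\[
M=\sup_{t\ge T}t\|\delta\xi(t)\|<\infty .
\]

We first claim that
\begin{equation}\label{lip}
\|\mathcal N(h)-\mathcal N(h^*)\|_2\lesssim t^{-2}\|\delta h\|.
\end{equation}
Any convex combination of $h$ and $h^*$ has the form $h_1+h_2$ of Lemma \ref{flat}. Norms on a finite dimensional space are equivalent, so $|h_1|\lesssim t^{-2}e^{-a|x|}$ for $a<\kappa$. Hence
\begin{align*}
|f'(\phi+h_1)-f'(\phi)|&\lesssim\phi^{p-2}|h_1|+\mathbf 1_{p>2}|h_1|^{p-1}\lesssim t^{-2},\\
|f'(\phi+h_1+h_2)-f'(\phi+h_1)|&\lesssim|h_2|^{p-1}+\mathbf 1_{p>2}|h_2| .
\end{align*}
Choose $k$ with $(k-1)\min(1,p-1)\ge2$. Then H\"older's inequality gives \eqref{lip}.

By \eqref{aut} and \eqref{lip},
\[
\partial_t\delta\xi=\cA\,\delta\xi-\delta\vartheta\,e_0+O_\HH(Mt^{-3}).
\]
The group $e^{t\cA}$ preserves $\la\LL z,z\ra$, so it is bounded on $\ZZ$. Integrating from infinity gives $\|\delta z\|\lesssim Mt^{-2}$. The two solutions have the same charge and momentum, so \eqref{QP} gives $|\delta\lambda_3|+|\delta b|\lesssim Mt^{-3}$. Consequently the derivatives of $\delta a$ and $\delta\lambda_2$ are $O(Mt^{-3})$, and $|\delta a|+|\delta\lambda_2|\lesssim Mt^{-2}$. Altogether,
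\begin{equation}\label{almost}
\delta\xi=\delta\lambda_1\,e_1+O(Mt^{-2}),\qquad\frac d{dt}\delta\lambda_1=\delta\lambda_2+O(Mt^{-3}).
\end{equation}
Next, \eqref{aut}, \eqref{QP}, \eqref{B} and Lemma \ref{nonl} give
\[
\frac d{dt}\delta\lambda_2=B(\xi)-B(\xi^*)+o(Mt^{-3})=\frac{12}{t^2}\,\delta\lambda_1+o(Mt^{-3}),
\]
where we used \eqref{almost} and $2\beta\sigma=12$.

The quantity $A=3\delta\lambda_1+t\,\delta\lambda_2$ is $O(M/t)$, and it satisfies $t\dot A=4A+o(M/t)$. Integrating from infinity gives $A=o(M/t)$. Therefore
\[
t\frac d{dt}\delta\lambda_1=-3\delta\lambda_1+o(M/t).
\]
Since $\delta\lambda_1(T)=0$, we get $\delta\lambda_1=o(M/t)$. By \eqref{almost}, $M\le o(1)M$, so $M=0$ if $T$ is large. Thus $\vec u(T)$ and $\vec u^*(T+s)$ differ by a phase. This proves uniqueness, and time reversal covers the solutions which are global for negative times. \qed

\section{Proof of Theorem \ref{multi}}

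\subsection{Interaction estimates}
We place the polygon in the plane $(x_1,x_2)$, with $\mathbf n_j$ at angle $2\pi j/N$. Let $\Gamma$ be the group generated by its symmetries and by the reflections $x_k\mapsto-x_k$, $k\ge3$. If $d=1$, let $\Gamma=\{\pm1\}$. All solutions in this section are $\Gamma$-invariant.

For radial $g$ and large $y$, write $g^y=\sum_jg(\cdot-y\mathbf n_j)$. Put $\varphi_j=\phi(\cdot-y\mathbf n_j)$ and
\[
\rho=\sum_{j\ne0}\la\varphi_0,\varphi_j\ra,\qquad\iota=\phi\big(y(\mathbf n_1-\mathbf n_0)\big),\qquad\mathcal I=f(\phi^y)-\sum_jf(\varphi_j).
\]
Here $\rho$ measures the overlap of the charges and $\iota$ the interaction energy. In this section $\gamma>0$ is a small constant which may decrease from line to line.

\begin{lem}\label{inter}
As $y\to\infty$, we have $\iota=o(\rho)$, $\log\rho/\log\iota\to1$ and $|d\rho/dy|\lesssim\rho$. Moreover, if $Y\in\YY$ and $Y_0=Y(\cdot-y\mathbf n_0)$, then
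\begin{gather*}
\|\mathcal I\|_2+\big\|Y_0\big(f'(\phi^y)-f'(\varphi_0)\big)\big\|_2\lesssim\rho^{\frac12+\gamma},\\
\la Y_0,\mathcal I\ra=O(\iota),\qquad NJ(\phi)-J(\phi^y)\sim\iota .
\end{gather*}
\end{lem}

\begin{proof}
We use the asymptotics in (F2). They show that $\log\rho/\log\iota\to1$. As $r\to\infty$, $\phi(x-r\mathbf n_0)/\phi(r\mathbf n_0)\to e^{\kappa x_1}$, and $\int\phi\,e^{\kappa x_1}=\infty$. So Fatou's lemma gives $\rho/\iota\to\infty$. The bound on $d\rho/dy$ follows from $|\nabla\phi|\lesssim\phi$.

In the region where $\varphi_k$ is the largest of the $\varphi_j$,
\[
\mathcal I\lesssim\varphi_k^{p-1}\sum_{j\ne k}\varphi_j\lesssim\sum_{j\ne k}(\varphi_k\varphi_j)^{\min(p,2)/2}.
\]
Also $\mathcal I=\sum_j\varphi_j\big((\phi^y)^{p-1}-\varphi_j^{p-1}\big)$ is a sum of positive terms. Hence $|Y_0||f'(\phi^y)-f'(\varphi_0)|\lesssim\mathcal I^{1-\epsilon}$ for every small $\epsilon>0$. This proves the $L^2$ bounds.

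In the same region, $|Y_0|\varphi_k^{p-1}\lesssim e^{-\kappa'|x-y\mathbf n_k|}$ for some $\kappa'>\kappa$. Since $\phi(x+x')\lesssim\phi(x')e^{\kappa''|x|}$ for every $\kappa''>\kappa$, we get $\la Y_0,\mathcal I\ra=O(\iota)$. For the same reason $\sum_{i\ne j}\int\varphi_i^p\varphi_j\sim\iota$.

Finally, expand $(\phi^y)^{p+1}$ around the largest $\varphi_k$. The error is $O\big(\sum_{j\ne k}(\varphi_k\varphi_j)^{\min(p+1,4)/2}\big)$. With \eqref{Ell}, this gives
\[
J(\phi^y)=NJ(\phi)-\frac12\sum_{i\ne j}\int\varphi_i^p\varphi_j+O(\rho^{1+\gamma}).\qedhere
\]
\end{proof}

\subsection{Control of the parameters}
Let $\vec v$ be $\Gamma$-invariant and close to $e^{i\theta}\Phi^y$ for some large $y$. By the implicit function theorem we can adjust $\theta$ and $y$ so that
\[
\vec v=e^{i\theta}(\Phi^y+\xi),\qquad\lambda_0(\xi_0)=a_1(\xi_0)=0,\qquad\text{where }\xi_0=\xi(\cdot+y\mathbf n_0).
\]
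By symmetry, $a_k(\xi_0)=0$ for $k\ge2$. We write $\lambda_j=\lambda_j(\xi_0)$, and define $\Lambda=\Lambda(y)>0$ by
\[
\beta\Lambda^2=\omega\rho/m .
\]
In the next lemma, $o(\cdot)$ refers to $y\to\infty$.

\begin{lem}\label{two}
There is $\varepsilon_1>0$ with the following property. Let $u$ be a solution with $Q=NQ_c$ and $S\le NS(\Phi)$. At any time when $y$ is large, $\|\xi\|\le\varepsilon_1$ and $|\lambda_1|\le2\Lambda$, we have
\begin{gather*}
\|\xi-\lambda_1e_1^y\|=o(\Lambda),\qquad\dot y=o(\Lambda),\\
\dot\lambda_1=\lambda_2+O(\Lambda^2),\qquad\dot\lambda_2=\beta(\Lambda^2-\lambda_1^2)+o(\Lambda^2).
\end{gather*}
\end{lem}

\begin{proof}
We have $Q(\Phi^y)=N(Q_c+\omega\rho)$. Expanding $Q(\vec v)=NQ_c$ and using the symmetry, we get
\begin{equation}\label{l3}
m\lambda_3=\omega\rho+Q(\xi)/N .
\end{equation}
Take a partition of unity $\chi_\infty^2+\sum_j\chi_j^2=1$ with gradients $O(1/y)$. Here $\chi_j$ equals $1$ on a ball of radius $\sim y$ around $y\mathbf n_j$, and the supports of the $\chi_j$ are disjoint. Up to $o(\|\xi\|^2)$, the form $\la S''(\Phi^y)\xi,\xi\ra$ is the sum of the translated forms of $\LL$ at the $\chi_j\xi$ and of a coercive free form at $\chi_\infty\xi$. The cutoff changes the coordinates of $\xi_0$ by $o(\|\xi\|)$. So \eqref{co} and \eqref{l3} give
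\[
\la S''(\Phi^y)\xi,\xi\ra\ge c\|\xi-\lambda_1e_1^y\|^2-C\|\xi\|(\rho+\|\xi\|^2)-o(\|\xi\|^2).
\]
Now expand $S(\vec v)\le NS(\Phi)$ around $\Phi^y$. By Lemma \ref{inter},
\[
\|\xi-\lambda_1e_1^y\|^2\lesssim\iota+\rho^{\frac12+\gamma}\|\xi\|+\|\xi\|^{2+\gamma}+o(\|\xi\|^2).
\]
For small $\varepsilon_1$ this gives first $\|\xi\|\lesssim\Lambda$, and then the first assertion, because $\iota=o(\rho)$.

The function $\xi_0$ satisfies \eqref{xi} with $\dot y\,\partial_1$ in place of $\dot y\cdot\nabla$, up to three changes. First, there is the source $(0,\mathcal I+(f'(\phi^y)-f'(\varphi_0))h)$, suitably translated. Its coordinates are $O(\iota+\rho^{1+\gamma})=o(\rho)$. Second, $\dot\theta$ and $\dot y$ also multiply the other solitons and their derivatives, whose coordinates are $O(\rho^{3/4})$. Third, $\mathcal N(h)$ is taken around $\phi^y$. This changes its coordinates by $o(\|\xi\|^2)$, by \eqref{pt} with $s=\phi^y\ge\varphi_0$, and because $Y_0(f''(\phi^y)-f''(\varphi_0))\to0$ uniformly.

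Taking coordinates as in Lemma \ref{mod}, we obtain
\[
\dot\theta=\lambda_1+O(\rho),\qquad\dot y=-b_1(\xi_0)+O(\rho)=o(\Lambda),\qquad\dot\lambda_1=\lambda_2+O(\rho).
\]
Using \eqref{l3}, \eqref{B} and $\xi=\lambda_1e_1^y+o(\Lambda)$, we also get $\dot\lambda_2=\omega\rho/m+\lambda_1^2B(e_1)+o(\rho)$.
\end{proof}

\subsection{The choice of the initial data}
The system in Lemma \ref{two} has a slowly moving saddle point at $(\lambda_1,\lambda_2)=(-\Lambda,0)$. Put
\[
\tau=\sqrt{2\beta\Lambda},\qquad\alpha=1+\frac{\lambda_1}\Lambda,\qquad A_\pm=\alpha\pm\frac{\lambda_2}{\tau\Lambda}.
\]
Fix a large $y_0$. Let $\mathcal T$ be the set of states with $Q=NQ_c$, $S\le NS(\Phi)$, and
\[
y\ge y_0,\qquad\|\xi\|\le\varepsilon_1,\qquad|A_+|\le\tfrac12,\qquad|A_-|\le1 .
\]
In $\mathcal T$ we have $|\alpha|\le\frac34$, so Lemma \ref{two} applies. Since $\dot\Lambda=o(\Lambda^2)$, it gives
\[
\dot A_+=\tau\big(A_+-\tfrac12\alpha^2+o(1)\big),\qquad\dot A_-=\tau\big(-A_-+\tfrac12\alpha^2+o(1)\big).
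\]
Here $\frac12\alpha^2\le\frac9{32}$. So if $y_0$ is large, the flow is strictly outgoing on $|A_+|=\frac12$ and strictly incoming on $|A_-|=1$. Also $\|\xi\|\lesssim\Lambda\ll\varepsilon_1$ and $|\dot y|\le1$. A solution can therefore leave $\mathcal T$ only through $|A_+|=\frac12$ or $y=y_0$.

Let $L\gg y_0$, and evaluate $\rho,\iota,\Lambda$ at $L$. For $-2\Lambda\le s\le0$ consider the data
\[
\vec v_s=\Phi^L+se_1^L+c(s)e_3^L,
\]
where $c(s)$ is chosen so that $Q(\vec v_s)=NQ_c$. At $c=0$ the charge is $NQ_c+O(\rho)$, and its derivative in $c$ is $-Nm+o(1)$. So $c(s)$ exists, is continuous, and is $O(\rho)$.

Since $\la\LL e_1,e_1\ra=0$, we have $\la S''(\Phi^L)e_1^L,e_1^L\ra=O(\rho^\gamma)$. By Lemma \ref{inter},
\[
S(\vec v_s)=J(\phi^L)+O(\rho^{1+\gamma})<NS(\Phi).
\]
As $D=(1+\omega^2)S-\omega\kappa^2Q$, these data have $D<0$, and $D\to0$ as $L\to\infty$.

Their parameters satisfy $|\theta|+|y-L|+|\lambda_2|=O(\rho^{5/4})$ and $\lambda_1=s+O(\rho)$. Thus $A_\pm=1+s/\Lambda+o(1)$. So there is a closed interval of values of $s$ on which $\vec v_s\in\mathcal T$, with $A_+=-\frac12$ at one end and $A_+=\frac12$ at the other.

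\subsection{End of the proof}
By Theorem \ref{main} (1), all these solutions blow up, and so they leave $\mathcal T$. Suppose that each of them reaches $|A_+|=\frac12$ while still $y>y_0$. By transversality, the sign of $A_+$ at the exit time is then a continuous and nonconstant function of $s$, which is impossible. Hence one of them, say $u_L$, stays in $\mathcal T$ on an interval $[0,T_L]$ with $y(T_L)=y_0$. Since $|\dot y|\le1$, we have $T_L\to\infty$ as $L\to\infty$.

Apply Lemma \ref{comp} to $u_L(T_L+\cdot)$ with $I=(-\infty,0]$. At time $T_L$ the solution is within $O(\Lambda(y_0))\ll c_*$ of a rotation of $\vec\phi_\omega^{\,y_0}$. So no profile escapes to infinity, and a subsequence of $\vec u_L(T_L)$ converges strongly. The limit generates an extremal solution $u$ on $(-\infty,0]$. By continuous dependence it stays in $\mathcal T$.

By Theorem \ref{main} (2) and time reversal, $\|u_t-i\omega u\|_2\to0$ as $t\to-\infty$. On the other hand, in $\mathcal T$ we have $|\lambda_1|\ge\Lambda/4$, and Lemma \ref{two} gives
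\[
\|u_t-i\omega u\|_2\sim\|\xi\|\sim\Lambda(y).
\]
Therefore $y(t)\to\infty$ and $\xi(t)\to0$ as $t\to-\infty$. The time reversal of $u$ is the required solution. \qed

\end{document}
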